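# Volumes and face numbers of polytopes whose vertices and facets are both known

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing the volume of a polytope is #P-hard even when complete lists of its vertices and of its facets are both given. Computing the f-vector from the vertex–facet incidence matrix is also #P-hard, which settles a problem of Kaibel and Pfetsch. For simple and simplicial polytopes, by contrast, we compute the f-vector from the incidences in polynomial time. The same algorithm decides whether a simplicial complex of arbitrary dimension, given by its facets, is Cohen–Macaulay. The proofs build on the simplex integration method of Baldoni, Berline, De Loera, Köppe and Vergne.

## 1. Introduction

Call a full-dimensional rational polytope $P\subset\mathbb R^d$ *doubly described* if it is given by both its complete vertex list and its complete list of facet inequalities. The dimension is part of the input, and the lists are promised to be correct. Hardness refers to polynomial-time Turing reductions.

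### Previous results

**Volume.** Volume computation is #P-hard from either description alone (Dyer and Frieze [DF], Khachiyan [Kh]). It remains so for order polytopes given by their facets (Brightwell and Winkler [BW]). Rademacher [Ra] proved that computing the centroid is #P-hard.

In these reductions the missing description is exponentially long, so they say nothing about doubly described polytopes. The second description can help: with both lists, volume is computable in polynomial time for simplicial polytopes, by coning over the facets, and for simple polytopes (Lawrence [La]). The question for general doubly described polytopes goes back at least to Büeler, Enge and Fukuda [BEF]. To my knowledge it has remained open.

**Face numbers.** Counting the vertices of a polytope given by inequalities is #P-hard (Dyer, Linial; see [KP, Problem 7]). Guo and Jerrum [GJ] recently showed that approximating this number is hard even for 0/1-polytopes. These results also depend on the vertex list being absent.

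Kaibel and Pfetsch [KP, Problem 14] list as open the complexity of computing the f-vector from the vertex–facet incidence matrix. They note that it is polynomial in fixed dimension, and for simplicial polytopes *if a shelling or partition is supplied*. Finding one is also on their list of open problems.

For arbitrary simplicial complexes given by facets, the f-vector [KP] and the Euler characteristic [RS] are #P-hard, and homology is NP-hard [AS]. The standard test for the Cohen–Macaulay property, Reisner's criterion, examines the homology of the link of every face. It takes time exponential in the dimension.

### New results

A polytope is *2-level* if the linear functional of each facet takes only two values on the vertices. The hypothesis #ETH says that, for some $\delta>0$, the satisfying assignments of a 3-CNF formula in $n$ variables cannot be counted in time $O(2^{\delta n})$.

**Theorem 1.** Consider doubly described 2-level 0/1-polytopes in $\mathbb R^d$ with at most $4d$ vertices and at most $2d$ facets.

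1. Computing their volume is #P-hard.
2. Under #ETH there is $c>0$ such that their volume cannot be computed in time $O(2^{cd})$.
3. Computing their centroid is #P-hard.

Part 2 is optimal up to the value of $c$, since a placing triangulation of $4d$ points can be built in time $2^{O(d)}$.

Let $\Phi(P)$ be the number of faces of $P$, including $\emptyset$ and $P$. Let $N(P)$ be the number of vertices plus the number of facets.

**Theorem 2.** Given the vertex–facet incidence matrix of a polytope $P$:

1. Computing $\Phi(P)$, and hence the f-vector, is #P-hard.
2. For some $c>0$, approximating $\Phi(P)$ within a factor $2^{cN(P)}$ is NP-hard.

Both statements hold even if $P$ is a doubly described 2-level 0/1-polytope.

Part 2 is again optimal up to $c$, since $1\le\Phi(P)\le 2^{N(P)}$.

**Theorem 3.** Fix a field. A deterministic polynomial-time algorithm takes the facet list of a simplicial complex of arbitrary dimension, decides whether the complex is Cohen–Macaulay over that field, and if so computes its f-vector.

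Consequently the f-vector is computable in polynomial time for simple or simplicial polytopes given by vertex–facet incidences, and for triangulated manifolds given by facets.

### Method

Baldoni, Berline, De Loera, Köppe and Vergne [BBDKV] show that integration is hard even over a simplex, and they express integrals of products of linear forms by a generating function. We realize such an integrand as the volume of the fibres of a polytope lying over the simplex. The polytope always has few facets. If each variable occurs in boundedly many of the forms, it also has few vertices. The generating function then identifies its volume with a matching polynomial.

Theorem 2 uses the same construction. For Theorem 3, we represent each facet by the vector of coefficients in Brion's formula for that simplex [BBDKV, §3.2].

## 2. Polytopes over a simplex

Let $J$ be a set of size $n$. Let $\mathcal A=(A_1,\dots,A_m)$, with $m\ge2$, be a list of subsets of $J$ such that every $j\in J$ lies in at least two members of the list. Repeated and empty sets are allowed. Put
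$$\ell_j(x)=\sum_{i:\,j\in A_i}x_i,\qquad A(S)=\bigcup_{i\in S}A_i\quad(S\subseteq[m]).$$

For an integer $r\ge1$, let $P_r(\mathcal A)$ be the set of $(x,y)\in\mathbb R^m\times\mathbb R^{J\times\{0,\dots,r\}}$ satisfying
$$x\ge0,\qquad y\ge0,\qquad \sum_{i=1}^m x_i=1,\qquad \sum_{s=0}^r y_{js}=\ell_j(x)\quad(j\in J).\tag{1}$$
This is a Cayley polytope of products of simplices.

The equations determine $x_m$ and all $y_{j0}$. Dropping these coordinates, we regard $P_r(\mathcal A)$ as a polytope in $\mathbb R^d$, where
$$d=m-1+rn.$$

**Lemma 4.** $P_r(\mathcal A)$ is a $d$-dimensional 2-level 0/1-polytope with exactly
$$\sum_{i=1}^m(r+1)^{|A_i|}\ \text{ vertices}\qquad\text{and}\qquad m+(r+1)n\ \text{ facets}.$$
Both lists and the incidence matrix can be written down in time polynomial in these numbers. Moreover,
$$\Phi(P_r(\mathcal A))=\sum_{S\subseteq[m]}\lambda^{|A(S)|},\qquad\text{where }\lambda=2^{r+1}-1.\tag{2}$$

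*Proof.* In a polytope of the form $\{z\ge0: Cz=b\}$, the nonempty faces correspond bijectively to the supports of its points. The points with a given support form the relative interior of the corresponding face.

In (1), the support of $x$ can be any nonempty $S\subseteq[m]$, and then $\ell_j(x)>0$ exactly for $j\in A(S)$. For such $j$, the support of $(y_{j0},\dots,y_{jr})$ can be any nonempty set $T_j\subseteq\{0,\dots,r\}$, independently for different $j$. For other $j$, this vector is zero. So the nonempty faces are indexed by the data $(S,(T_j)_{j\in A(S)})$, and their dimensions are
$$|S|-1+\sum_{j\in A(S)}(|T_j|-1).$$
This gives the dimension $d$. It also gives (2), where the term $S=\emptyset$ counts the empty face.

A vertex is obtained by choosing $i$, setting $x_i=1$, setting one $y_{js}=1$ for each $j\in A_i$, and setting all other coordinates to zero. This gives the vertex list.

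Removing any one coordinate from the full support gives a valid support, whose face has dimension $d-1$. For $x_i$ this holds because $m\ge2$ and $A([m]\setminus\{i\})=J$. For $y_{js}$ it holds because $r\ge1$. So the inequalities in (1) define distinct facets, and there are no others. Each coordinate is 0 or 1 on the vertices, so the polytope is 2-level. ∎

## 3. Volume: proof of Theorem 1

Give the simplex $\Delta=\{x\in\mathbb R^m_{\ge0}:\sum x_i=1\}$ the measure $dx=dx_1\cdots dx_{m-1}$. We use the following case of the formula in [BBDKV, §3.2]. For any linear forms $\ell_1,\dots,\ell_n$ on $\mathbb R^m$,
$$(m-1+n)!\int_\Delta \ell_1\cdots\ell_n\,dx=[t_1\cdots t_n]\prod_{i=1}^m\frac1{1-\sum_j t_j\ell_j(e_i)},\tag{3}$$
where the brackets denote coefficient extraction.

To verify (3), note that for small $t$ the product is the integral of $\exp(-\sum x_i+\sum t_j\ell_j(x))$ over $\mathbb R^m_{\ge0}$. The coefficient is therefore the integral of $\ell_1\cdots\ell_n\,e^{-\sum x_i}$ over the orthant. Integrating along rays gives the left side.

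Let $G=(V,E)$ be a simple graph with $n\ge1$ vertices. Its multivariate matching polynomial is
$$\mu(G;q)=\sum_{M\text{ matching of }G}\ \prod_{v\text{ not covered by }M}q_v.$$
In particular, $\mu(G;0)$ is the number of perfect matchings.

Given integers $q_v\ge\max(2,\deg v)$, take $J=V$. Let $\mathcal A$ consist of the edges of $G$ together with $q_v-\deg v$ copies of each singleton $\{v\}$. Then $v$ lies in exactly $q_v$ members of $\mathcal A$. Put $P(G,q)=P_1(\mathcal A)$.

By Lemma 4, this polytope has dimension $d=m-1+n$, at most $4m\le4d$ vertices, and $m+2n\le2d$ facets. So it belongs to the class in Theorem 1. Also $d\le n+\sum_v q_v$.

**Proposition 5.** $\ d!\,\operatorname{vol}P(G,q)=\mu(G;q)$.

*Proof.* The fibre over $x\in\Delta$ is the box $\prod_v[0,\ell_v(x)]$. Hence the volume is $\int_\Delta\prod_v\ell_v\,dx$, and (3) applies.

The required coefficient can be computed modulo all the squares $t_v^2$. In that quotient ring,
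$$\frac1{1-t_v}=1+t_v$$
and
$$\frac1{1-t_u-t_v}=1+t_u+t_v+2t_ut_v=(1+t_u)(1+t_v)(1+t_ut_v).\tag{4}$$
The product in (3) therefore equals
$$\prod_{v\in V}(1+t_v)^{q_v}\prod_{uv\in E}(1+t_ut_v)=\prod_{v\in V}(1+q_vt_v)\prod_{uv\in E}(1+t_ut_v).\tag{5}$$
To obtain the monomial $\prod_v t_v$, one selects pairwise disjoint edges from the second product and the term $q_vt_v$ for every uncovered vertex. Its coefficient is $\mu(G;q)$. ∎

For example, a triangle with all $q_v=2$ gives a 5-polytope with 12 vertices, 9 facets and volume $14/5!$.

**Proof of part 1.** Set all $q_v$ equal to one variable $q$. Then $\mu(G;q)$ is a polynomial of degree $n$. By Proposition 5, its values at $q=n+1,\dots,2n+1$ are obtained from the volumes of doubly described polytopes of dimension $O(n^2)$. Interpolation gives $\mu(G;0)$. Counting perfect matchings is #P-hard [Va]. ∎

**Proof of part 2.** Curticapean [Cu, Theorem 1.1 and the paragraph before it] proved the following. Under #ETH there are $\varepsilon,C>0$ such that perfect matchings cannot be counted in time $O(2^{\varepsilon n})$ in simple graphs with $n$ vertices and at most $Cn$ edges. We apply his block interpolation method to such a graph.

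Fix an integer $b$ with $(b+1)^{1/b}\le2^{\varepsilon/3}$. Partition $V$ into $\lceil n/b\rceil$ blocks of size at most $b$, and set $q_v=z_B$ for $v$ in block $B$. The resulting polynomial has degree at most $b$ in each $z_B$.

Let $D_B=\sum_{v\in B}\deg v$, and consider the grid
$$z_B\in\{D_B+2,\dots,D_B+b+2\}.$$
It has $O(2^{\varepsilon n/3})$ points. Lagrange interpolation in each variable recovers $\mu(G;0)$ from the values on the grid, with polynomial work per point.

At each grid point, Proposition 5 applies with
$$d\le n+\sum_v q_v\le n+(b+2)n+2b|E|\le C'n,\qquad C'=b+3+2bC.$$
Put $c=\varepsilon/(3C')$. An $O(2^{cd})$ volume algorithm would count perfect matchings in time $2^{2\varepsilon n/3}n^{O(1)}$, a contradiction. ∎

**Proof of part 3.** Let all $q_v$ equal some $q\in\{n+1,\dots,2n+1\}$. Fix $v\in V$ and an index $i$ with $A_i=\{v\}$.

Apply (3) with the additional linear form $x_i$ and an additional variable $t_0$. The $i$-th factor changes from $(1-t_v)^{-1}$ to $(1-t_v-t_0)^{-1}$. By (4), this multiplies (5) by $(1+t_0)(1+t_0t_v)$. Hence
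$$(d+1)!\int_{P(G,q)}x_i=\mu(G;q)+\mu(G-v;q).$$
If $\bar x_i$ is the value of $x_i$ at the centroid, it follows that
$$(d+1)\bar x_i-1=\frac{\mu(G-v;q)}{\mu(G;q)}.$$

Delete the vertices one at a time, keeping $q$ fixed, and multiply these ratios. The graph with no vertices has $\mu=1$, so $n$ centroid computations give $\mu(G;q)$. Now interpolate as in part 1. ∎

## 4. Counting faces: proof of Theorem 2

Let $H$ be a simple graph on $[m]$, with $m\ge2$ and maximum degree at most $D$. Take $J=E(H)$, and let $A_i$ be the set of edges at vertex $i$. Each edge lies in exactly two of these sets. Write $P_r(H)=P_r(\mathcal A)$. By Lemma 4,
$$N(P_r(H))\le m\left((r+1)^D+1+\tfrac12(r+1)D\right).\tag{6}$$

Let $e(U)$ be the number of edges with both ends in $U$. If $U=[m]\setminus S$, then $|A(S)|=|E(H)|-e(U)$. So (2) becomes
$$\Phi(P_r(H))=\lambda^{|E(H)|}Z_r(H),\qquad Z_r(H)=\sum_{U\subseteq[m]}\lambda^{-e(U)}.\tag{7}$$

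**Proof of part 1.** Counting independent sets in graphs of maximum degree 3 is #P-hard [Gr]. Given such a graph $H$, take $r=m$. By (6), both descriptions of $P_r(H)$ have polynomial size.

Each independent set contributes 1 to $Z_r(H)$. The other sets contribute at most $2^m/\lambda<1$ in total. So $\lfloor Z_r(H)\rfloor$ is the number of independent sets, and (7) recovers it from $\Phi(P_r(H))$. ∎

**Proof of part 2.** Write $\alpha(H)$ for the independence number. We use a standard consequence of the PCP theorem [PY, ALMSS]. There are constants $D$ and $0<b<a<1$ such that, for $m$-vertex graphs of maximum degree at most $D$, it is NP-hard to distinguish $\alpha(H)\ge am$ from $\alpha(H)\le bm$.

Fix an integer $k\ge3/(a-b)$. Form the usual blow-up $H_k$ by replacing each vertex with $k$ copies and each edge with a complete bipartite graph. Take $r=k$, so that $\lambda\ge2^k$. We claim that
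$$2^{k\alpha(H)}\le Z_k(H_k)\le2^{k\alpha(H)+m}.\tag{8}$$

For the lower bound, count the subsets of an independent set of size $k\alpha(H)$ in $H_k$.

For the upper bound, group the sets $U\subseteq V(H_k)$ by their image $I\subseteq[m]$. At most $2^{k|I|}$ sets have image $I$, and each spans at least $e(I)$ edges. Deleting one end of every edge inside $I$ shows that $|I|-e(I)\le\alpha(H)$. So each of the $2^m$ groups contributes at most
$$2^{k|I|}\lambda^{-e(I)}\le2^{k\alpha(H)}.$$
This proves (8).

Thus $\log_2Z_k(H_k)\ge kbm+3m$ in the first case of the gap problem, and $\log_2Z_k(H_k)\le kbm+m$ in the second. Since $k$ and $D$ are constants, (6) applied to $H_k$ gives $N(P_k(H_k))\le Cm$ for a constant $C$.

Put $c=1/(2C)$. By (7), a factor-$2^{cN}$ approximation of $\Phi(P_k(H_k))$ determines $\log_2Z_k(H_k)$ to within $m/2$. This distinguishes the two cases. ∎

## 5. Cohen–Macaulay complexes: proof of Theorem 3

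Cohen–Macaulay complexes are pure, and purity can be read off the facet list. So let $K$ be a pure complex on $[n]$ with $m$ facets, each having $d\ge1$ vertices. A *ridge* is a face with $d-1$ vertices. Let $\rho$ be the number of ridges.

With $f_{j-1}$ the number of $j$-element faces, the h-vector is defined by
$$h(t)=\sum_{k=0}^d h_kt^k=\sum_{j=0}^d f_{j-1}\,t^j(1-t)^{d-j}.$$
This definition gives
$$h(1)=m,\qquad h'(1)=dm-\rho,\qquad f_{j-1}=\sum_{k\le j}\binom{d-k}{j-k}h_k.\tag{9}$$

We use three standard facts about the Stanley–Reisner ring $R=\mathbb F[K]$ over a field $\mathbb F$ [St, Chapters I and II].

- Its Hilbert series is $h(t)/(1-t)^d$.
- If $R$ is a finite module over a polynomial subring generated by linear forms, then $R$ is Cohen–Macaulay if and only if it is free over that subring. In that case it has a homogeneous basis.
- By Reisner's criterion, the Cohen–Macaulay property depends only on the characteristic of $\mathbb F$. It holds for triangulated spheres and for vertex links in triangulated manifolds.

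### One point for each facet

Extending $\mathbb F$ if necessary, choose distinct $a_1,\dots,a_n\in\mathbb F$. For each facet $F$, define $p_F\in\mathbb F^n$ by
$$(p_F)_i=\prod_{j\in F\setminus\{i\}}\frac1{a_i-a_j}\quad(i\in F),\qquad (p_F)_i=0\quad(i\notin F).$$
These are the coefficients in Brion's formula for the simplex $F$ and a linear form with vertex values $a_i$.

Let $W_k\subseteq\mathbb F^m$ be the space of evaluation vectors $(g(p_F))_F$ of polynomials $g$ of degree at most $k$, and let $W_{-1}=0$. The monomial $\prod_{i\in F}x_i$ is nonzero at $p_F$ and vanishes at all the other points. Therefore $W_d=\mathbb F^m$. Put
$$\eta_k=\dim W_k-\dim W_{k-1}\qquad(0\le k\le d).$$

**Proposition 6.** For every choice of distinct $a_i$,
$$\sum_{k=0}^d k\,\eta_k\ \ge\ dm-\rho.$$
Equality holds if and only if $K$ is Cohen–Macaulay over $\mathbb F$. In that case $\eta_k=h_k$ for all $k$.

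Reading the h-vector of a Cohen–Macaulay scheme from a zero-dimensional linear section is classical. The determinant argument below is modelled on Saito's freeness criterion [Sa].

*Proof.* **Step 1: embedding $R$ in a free module.** Put $v_i=(1,a_i,\dots,a_i^{d-1})\in\mathbb F^d$. Any $d$ of these vectors are linearly independent. Define $\theta:\mathbb F^n\to\mathbb F^d$ by $\theta(x)=\sum_i x_iv_i$.

For each facet $F$, the map $\theta$ restricts to an isomorphism on the coordinate subspace $\mathbb F^F$. Let $\sigma_F:\mathbb F^d\to\mathbb F^F\subseteq\mathbb F^n$ be its inverse. Lagrange interpolation shows that $\sum_{i\in F}a_i^s(p_F)_i$ is $0$ for $0\le s<d-1$ and is $1$ for $s=d-1$. Hence
$$p_F=\sigma_F(u),\qquad u=(0,\dots,0,1).$$

Let $\Lambda=\mathbb F[z_1,\dots,z_d]$. For $g\in\mathbb F[x_1,\dots,x_n]$, put $g_F=g\circ\sigma_F\in\Lambda$, so that $g_F(u)=g(p_F)$. The kernel of $g\mapsto(g_F)_F$ is $\bigcap_F(x_i:i\notin F)$, which is the Stanley–Reisner ideal. We thus identify $R$ with a graded subring of $\Lambda^m$.

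The $s$-th coordinate of $\theta$ maps to $(z_s,\dots,z_s)$. So $R$ contains the diagonal copy of $\Lambda$. As a submodule of $\Lambda^m$, it is finite over $\Lambda$.

**Step 2: a common divisor of determinants.** For a ridge $\tau$, let $c_\tau$ be the number of facets containing it. Let $L_\tau\in\Lambda$ be a nonzero linear form vanishing on the hyperplane spanned by $\{v_i:i\in\tau\}$. Distinct ridges give nonproportional forms, because their union has at least $d$ elements. Set
$$\Pi=\prod_\tau L_\tau^{\,c_\tau-1},\qquad\text{so that}\qquad\deg\Pi=\sum_\tau(c_\tau-1)=dm-\rho.$$

We claim that $\Pi$ divides the determinant of every $m\times m$ matrix whose columns lie in $R\subseteq\Lambda^m$.

Suppose the facets $F$ and $F'$ contain $\tau$. The linear maps $\sigma_F$ and $\sigma_{F'}$ agree on the hyperplane $L_\tau=0$, since both send $v_i$ to the $i$-th unit vector for $i\in\tau$. So each coordinate of their difference is a multiple of $L_\tau$, and $g_F\equiv g_{F'}\pmod{L_\tau}$ for all $g$.

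Among the $c_\tau$ rows indexed by facets containing $\tau$, subtract one from the others. This produces $c_\tau-1$ rows divisible by $L_\tau$, so $L_\tau^{c_\tau-1}$ divides the determinant. The forms $L_\tau$ are pairwise coprime, and the claim follows.

**Step 3: the inequality.** Choose monomials $b_1,\dots,b_m$, exactly $\eta_k$ of them of degree $k$, whose evaluation vectors form a basis of $\mathbb F^m$. Let $B$ be the matrix over $\Lambda$ whose columns are their images in $R$.

The determinant of $B$ is nonzero at $u$, and it is homogeneous of degree $\sum k\eta_k$. By Step 2 it is divisible by $\Pi$. This proves the inequality.

**Step 4: equality implies Cohen–Macaulay.** If equality holds, $\det B$ is a nonzero scalar multiple of $\Pi$. Let $g\in R$, and let $B_j(g)$ be $B$ with column $j$ replaced by $g$. Cramer's rule gives
$$g=\sum_{j=1}^m\frac{\det B_j(g)}{\det B}\,b_j.$$
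By Step 2, every coefficient lies in $\Lambda$. So $b_1,\dots,b_m$ form a $\Lambda$-basis of $R$, and $R$ is Cohen–Macaulay.

**Step 5: the converse.** Suppose $R$ is Cohen–Macaulay, and take a homogeneous $\Lambda$-basis. By the Hilbert series, it has $h_k$ elements of degree $k$, and $h(1)=m$ elements in total.

Every element of $R$ of degree at most $k$ is a $\Lambda$-combination of the basis elements of degree at most $k$. Evaluating at $u$ shows that the evaluation vectors of those basis elements span $W_k$. Since $W_d=\mathbb F^m$, the evaluation vectors of all $m$ basis elements are linearly independent.

Hence $\dim W_k=h_0+\dots+h_k$, so $\eta_k=h_k$. By (9), $\sum k\eta_k=h'(1)=dm-\rho$. ∎

### The algorithm

In characteristic zero, work over $\mathbb Q$ with $a_i=i$. In characteristic $p$, use the smallest field of that characteristic with at least $n$ elements. It has at most $pn$ elements and can be constructed by exhaustive search.

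We compute the $\eta_k$ degree by degree, as in the Buchberger–Möller algorithm [MB].

1. Compute the points $p_F$. Compute $\rho$ by listing the ridges of all facets and removing duplicates.
2. Start with $\mathcal B_0=\{1\}$ and $\eta_0=1$.
3. For $k=1,\dots,d$, initialize $\mathcal B_k=\mathcal B_{k-1}$. Run through the monomials $x_ib$ with $i\in[n]$ and $b\in\mathcal B_{k-1}$. Add one to $\mathcal B_k$ whenever its evaluation vector is independent of those already present. Put $\eta_k=|\mathcal B_k|-|\mathcal B_{k-1}|$.
4. Report that $K$ is Cohen–Macaulay if and only if $\sum k\eta_k=dm-\rho$. In that case compute the f-vector from (9) with $h=\eta$.

The space $W_k$ is spanned by $W_{k-1}$ and its coordinatewise products with the evaluation vectors of the $x_i$. By induction, $\mathcal B_k$ gives a basis of $W_k$. Correctness now follows from Proposition 6.

Since $|\mathcal B_k|\le m$, there are at most $dnm$ rank computations, on matrices of size at most $m\times(m+1)$. Each entry is a product of at most $d$ coordinates of some $p_F$, so over $\mathbb Q$ it has $O(d^2\log(n+1))$ bits. The running time is therefore polynomial.

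For a simplicial polytope, the incidence matrix is the facet list of its boundary sphere, which is Cohen–Macaulay. For a simple polytope, transpose the matrix and use duality. For a triangulated manifold $K$ of positive dimension, apply the algorithm to every vertex link and use
$$j\,f_{j-1}(K)=\sum_v f_{j-2}(\operatorname{lk}v)\qquad(j\ge1).$$
This proves Theorem 3. ∎
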